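\documentclass{amsbook}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\Wb}{\overline W}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{center}
{\Large\bf Characters and Completion}

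\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\large ABSTRACT}

\medskip
We prove that a connected finite complex is either $\Z/p$-bad for every prime $p$, or $\Z/p$-good with nilpotent $p$-completion for all but finitely many $p$. The second case occurs exactly when the trivial character is an isolated point of its characteristic variety.

At a fixed prime, we show that a curve of mod $p$ characters with nonzero twisted cohomology, passing through the trivial character, forces the completion to have uncountable mod $p$ homology. The fundamental group is arbitrary, and the cohomology may lie in any degree.

\chapter*{Introduction}

The Bousfield-Kan completion $X\to X^\wedge_p$ is meant to retain the part of a space that mod $p$ homology can see. One calls $X$ {\bf $\Z/p$-good} if this map is an isomorphism on mod $p$ homology, and {\bf $\Z/p$-bad} otherwise. On good spaces completion is idempotent and agrees with homology localization, so the Bousfield-Kan spectral sequence has the intended target. Completion can be formed with respect to a triple in a model category \cite{RB}, and one always wants to know when it behaves in this way. The question has remained open for the original triple, even on finite complexes.

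Nilpotent spaces are good, as are spaces whose fundamental group is finite or $p$-perfect \cite{BK}. Further good spaces were found in \cite{DDK} and \cite{Bo}. Bousfield \cite{Bo} proved that $S^1\vee S^n$ is bad, and Ivanov and Mikhailov \cite{IM1} proved that $H_2((S^1\vee S^1)^\wedge_p;\F_p)$ is uncountable. See \cite{BF} for groups with free quotients, and \cite{IM2}, \cite{Go} for the rational completion of wedges. These proofs of badness start from a wedge or a free group.

We settle the question for every finite complex, at all but finitely many primes. Let $X$ be connected, with fundamental group $\pi$. For an algebraically closed field $\Bbbk$, the {\bf characteristic varieties} of $X$ are
\[
\cV^d(X;\Bbbk)=\{\rho\in\Hom(\pi,\Bbbk^\times): H^d(X;\Bbbk_\rho)\neq0\},
\qquad \cV(X;\Bbbk)=\bigcup_d\cV^d(X;\Bbbk).
\]
If $X$ has finite skeleta, each $\cV^d$ is an algebraic set, given by rank conditions on the cellular boundary matrices.

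\begin{thmA}
For a connected finite complex $X$ the following are equivalent.
\begin{enumerate}
\item $X$ is $\Z/p$-good for at least one prime $p$.
\item For all but finitely many primes $p$, the space $X$ is $\Z/p$-good and $X^\wedge_p$ is nilpotent.
\item The trivial character is an isolated point of $\cV(X;\C)$.
\end{enumerate}
\end{thmA}

For instance, a finite complex with positive first Betti number and nonzero Euler characteristic is bad at every prime. The main part of Theorem A is a statement about one prime.

\begin{thmB}
Let $X$ be a connected complex with finite skeleta, and let $b=\dim H_1(X;\Q)$. Suppose that the trivial character lies on a component of $\cV^d(X;\overline\F_p)$ of positive dimension. Then $H_n(X^\wedge_p;\F_p)$ is uncountable for some $n\le(b+1)d$. In particular $X$ is $\Z/p$-bad.
\end{thmB}

Exceptional primes do occur in Theorem A. Theorem B detects some of them, but we do not determine them all.

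\bigskip

Let us first recall what happens for a wedge of circles in \cite{Bo} and \cite{IM1}. After completion, a generator acting on $\F_p[[x]]$ by $1+x$ acquires all its $p$-adic powers. These powers generate a subfield $k$ of $K=\F_p((x))$, and the Baire category theorem shows that $K$ is very large over $k$. Classes in $K\otimes_kK$ are then lifted to $H_2$ of the completion by means of Hopf's formula.

We borrow the field $k$ and the use of Baire category from these papers. The lifting step is not available for a general complex. The twisted classes may have high degree and need not be spherical, and we have no way of writing down cycles in the completion.

We therefore work with cocycles. The hypothesis of Theorem B provides nontrivial characters $\psi_1,\dots,\psi_r$ with values in a field $K$ of Laurent series and with product $1$, and continuous cocycles $\alpha_i$ on the completion, twisted by the $\psi_i$. If the completion has countable homology, a cup product argument shows that one of these cocycles is {\bf decomposable}. This means that, on a nonmeager set of simplices, its value is a $k$-linear combination of fixed functions of the faces.

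If the coefficients of this combination were constant, the cocycle would be close to a coboundary. But $k$ is uncountable, so Baire category cannot make them constant. Instead we move them to constants by a homotopy. This is possible because all algebraic relations among $p$-adic powers follow from binomial ones, so that the coefficients can be deformed within a simplicial abelian group. We conclude that the cocycle vanishes on a certain homotopy fiber. Nakayama's lemma shows that a class of lowest degree cannot vanish there.

\subsection*{Organization of the paper}

Chapter \ref{ch1} proves Theorem B. Chapter \ref{ch2} deduces Theorem A, and ends with examples and a conjecture about the exceptional primes. Appendix \ref{appA} contains the Baire category arguments, and Appendix \ref{appB} the result on $p$-adic powers. The Appendices use only the notation of Sections \ref{secModel} and \ref{secChar}.

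Chains and cochains are unnormalized. Countable sets may be finite. A property holds for a {\bf generic} point if it holds on a comeager set.

\chapter{The Criterion for Badness}\label{ch1}

This Chapter contains the proof of Theorem B.

Sections \ref{secModel} and \ref{secChar} set up the completion, the characters and the cocycles. Section \ref{secDec} shows that countable homology makes one of the cocycles decomposable.

Section \ref{secFrames} records the linear algebra of a decomposable cocycle in finitely many matrices, which we call a frame. Section \ref{secDeform} deforms the frames to constant ones over a homotopy fiber. Section \ref{secProofB} derives the contradiction.

\section{A Compact Model for the Completion}\label{secModel}

We may take $X$ to be a reduced simplicial set with finitely many simplices in each dimension. Let $\cG$ be the degreewise pro-$p$ completion of its Kan loop group. By \cite[Chap.~IV, 4.1]{BK}, the natural map
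\[
\iota:X\lra Y=\Wb\cG
\]
is a model for $X\to X^\wedge_p$. The group $G=\pi_1Y$ is the pro-$p$ completion of $\pi$.

The lower $p$-central series gives quotients $\cG^{(s)}$ of $\cG$ that are finite $p$-groups in each degree, with $\cG^{(0)}=1$. Put $Y^{(s)}=\Wb\cG^{(s)}$. Then $Y$ is the limit of the $Y^{(s)}$, a tower of Kan fibrations between reduced, degreewise finite Kan complexes. For a finite simplicial set $P$, the set $Y(P)=\Hom(P,Y)$ is therefore a compact metrizable space. We write $y|L$ for the restriction of $y\in Y(P)$ to a subcomplex $L$.

If $M$ is a finite $p$-primary continuous $G$-module, then
\begin{equation}\label{eqCont}
\iota^*:H^*_{\rm cont}(Y;M)\lra H^*(X;M)
\end{equation}
is an isomorphism. Indeed, both sides are computed by the spectral sequence of a simplicial group, and a free group of finite rank has the same cohomology with coefficients in $M$ as its pro-$p$ completion.

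\section{Characters with Values in Power Series}\label{secChar}

For the rest of the Chapter we assume the hypothesis of Theorem B.

\begin{lemma}\label{lemChar}
There are a power $q$ of $p$ and nontrivial characters
\[
\psi_1,\dots,\psi_r:\pi\lra 1+x\F_q[[x]],\qquad 2\le r\le b+1,
\]
such that $\psi_1\cdots\psi_r=1$ and $H^d(X;K_{\psi_i})\ne0$ for all $i$, where $K=\F_q((x))$.
\end{lemma}

\begin{proof}
Choose an irreducible curve $C\subset\cV^d(X;\overline\F_p)$ through $1$. It lies in the identity component of the character group, a torus of dimension $b$. Multiplication maps $C^{b+1}$ to this torus, so the fiber over $1$ contains a curve through $(1,\dots,1)$. A branch of that curve is parametrized by power series over some $\F_q$. Its $b+1$ coordinates are characters with values in $1+x\F_q[[x]]$. They have product $1$, they satisfy the rank conditions defining $\cV^d$, and they are not all trivial. Discard the trivial ones.
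\end{proof}

Each $\psi_i$ extends continuously to $G$. We regard it as a function on the edges of $Y$, so that the twisted coboundary is
\[
(\delta\alpha)(y)=\psi_i(y|01)\,\alpha(d_0y)+\sum_{c\ge1}(-1)^c\alpha(d_cy).
\]

\begin{construction}\label{consAlpha}
Let $j_i$ be the {\it least} degree in which $H^*(X;K_{\psi_i})$ is nonzero. Since $\psi_i$ is nontrivial, $1\le j_i\le d$. Choose a continuous $\psi_i$-twisted cocycle
\[
\alpha_i:Y_{j_i}\lra K
\]
whose restriction to $X$ is not a coboundary. To see that one exists, apply \eqref{eqCont} to the modules $\F_q[x]/x^n$, pass to the limit of the surjective towers of cochain complexes, and invert $x$. Put $m=j_1+\dots+j_r\le(b+1)d$.
\end{construction}

\begin{construction}\label{consField}
Let $A\subset1+x\F_q[[x]]$ be the closed subgroup generated by the images of the $\psi_i$. It is a finitely generated abelian pro-$p$ group. Let $F\subset K$ be a countable subfield that contains $\F_q$ and the $\psi_i(\pi)$, and is closed under the Hasse derivatives
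\[
\partial^{[n]}\Big(\sum_e a_ex^e\Big)=\sum_e\binom en a_ex^{e-n}.
\]
Put $k=F(A)$, so that $F\subset k\subset K$.
\end{construction}

Unless stated otherwise, spans and linear maps in this Chapter are over $k$. The field $k$ is $\sigma$-compact: each element is a value $\Phi(t)/\Psi(t)$, where $\Phi,\Psi$ are polynomials over $F$ and $t$ lies in the open subset $\Psi\ne0$ of some $A^N$. Consequently the relation ``$v$ is in the span of $w_1,\dots,w_n$'' is a Borel subset of $K^{n+1}$.

\section{Countable Homology and Decomposable Cocycles}\label{secDec}

This is the only Section that uses the homology of $Y$.

\begin{defn}
A continuous function $\alpha:Y_j\to K$ is {\bf decomposable} if there are countably many Borel functions $f_\nu:Y_{j-1}\to K$ such that, for a nonmeager set of $y\in Y_j$, the value $\alpha(y)$ lies in the span of the elements $f_\nu(d_cy)$, $0\le c\le j$.
\end{defn}

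\begin{prop}\label{propDec}
If $H_n(Y;\F_p)$ is countable for all $n\le m$, then one of $\alpha_1,\dots,\alpha_r$ is decomposable.
\end{prop}

\begin{proof}
Step 1. Choose a countable subcomplex that carries the homology of $Y$ in degrees $\le m$. Adjoin a filling for each of its cycles that bounds in $Y$, and repeat. The union is a countable subcomplex $Y^0$ with $H_n(Y,Y^0;\F_p)=0$ for $n\le m$.

By induction on $n\le m$, choose for each $y\in Y_n$ an $(n+1)$-chain $h(y)$ with
\begin{equation}\label{eqHomotopy}
y-h(\partial y)-\partial h(y)\in C_n(Y^0;\F_p),
\end{equation}
where $h$ is extended linearly. This is possible because $y-h(\partial y)$ is a relative cycle.

The choice can be made Borel. Code a chain by a point of $\coprod_N(\F_p\times Y_{n+1})^N$. For a fixed chain $w$ the condition $\partial c=w$ is closed, since it can be tested in the $Y^{(s)}$. For fixed $y$ there are countably many permitted values of $\partial h(y)$. So the permitted codes form a $\sigma$-compact set, and Theorem \ref{thmAK} applies.

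\medskip
Step 2. Let $P=\Delta[j_1]\times\dots\times\Delta[j_r]$. Write $P=\Delta[j_i]\times P_i$, and put
\[
\partial_iP=\partial\Delta[j_i]\times P_i,\qquad L_i=\Delta[j_i]\times\{0\}.
\]
For $f\in Y(P)$, let $E_i(f)\subset Y$ be the subcomplex generated by $Y^0$, by $f(\partial_iP)$, and by the simplices listed in $h(f\theta)$ for the $(m-1)$-simplices $\theta$ of $\partial_iP$. The fundamental chain $[P]$ has its boundary in $\bigcup\partial_iP$. By \eqref{eqHomotopy},
\begin{equation}\label{eqNull}
f_*[P]=0\quad\text{in}\quad H_m\Big(Y,\bigcup_iE_i(f);\F_p\Big).
\end{equation}

We claim that for every $f$ there is an $i$ such that $\alpha_i(f|L_i)$ lies in the span of the values of $\alpha_i$ on $E_i(f)$. Otherwise there are linear maps $\phi_i:K\to k$ that vanish on these spans and send $\alpha_i(f|L_i)$ to $1$. Since $\psi_i$ takes values in $k$, the function $u_i=\phi_i\alpha_i$ is a cocycle of the pair $(Y,E_i(f))$ with coefficients in $k_{\psi_i}$. The product $u_1\cup\dots\cup u_r$ has {\it untwisted} coefficients, so it vanishes on $f_*[P]$ by \eqref{eqNull}. On the other hand $f^*u_i$ is nonzero on $L_i$, so it generates $H^{j_i}(P,\partial_iP)$. By the K\"unneth theorem the product of these classes is nonzero on $[P]$. This proves the claim.

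\medskip
Step 3. Some $i$ works for a nonmeager set of $f$. The values of $\alpha_i$ on $E_i(f)$ are enumerated by countably many Borel functions of $f$, each depending only on $f|(\tau\times P_i)$ for one facet $\tau$ of $\Delta[j_i]$. Finitely many of these functions suffice on a nonmeager set. By Proposition \ref{propMove}, applied to Example (i), we can replace them by countably many Borel functions of the $f|(\tau\times\{0\})$. These are the faces of $f|L_i$. The restriction $Y(P)\to Y(L_i)$ is continuous and open, so $\alpha_i$ is decomposable.
\end{proof}

\section{Frames. The Prism Argument}\label{secFrames}

In this Section and the next we suppose that $\alpha_i$ is decomposable, and we write $\alpha,\psi,j$ for $\alpha_i,\psi_i,j_i$.

\subsection{Exactness on horns}

Suppose that for each $n$ we have a countable set $\cF_n$ of Borel functions $Y_n\to K$, and that these sets are closed under composition with face maps. For $y\in Y_n$, let $\cA(y)$ be the span of the $f(y)$ with $f\in\cF_n$. For $n\ge1$ and a vertex $v$ of $\Delta[n]$ we get a complex
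\begin{equation}\label{eqHorn}
\bigoplus_{\substack{c<c'\\ c,c'\ne v}}\cA(d_cd_{c'}y)\overset{\partial}{\lra}
\bigoplus_{c\ne v}\cA(d_cy)\overset{\rho}{\lra}\cA(y).
\end{equation}
Here $\rho$ is the sum, and $\partial$ is the difference of the two inclusions.

\begin{lemma}\label{lemHorn}
The sets $\cF_n$ can be enlarged, keeping them countable, so that all the complexes \eqref{eqHorn} are exact in the middle for generic $y$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{propMove} to Example (ii), for all $n$ and $v$ and all finite collections of functions already chosen. Adjoin the resulting functions and their composites with face maps, and repeat countably many times. Then, for generic $y$, for $c\ne v$, and for any set $J$ of indices different from $c$ and $v$,
\[
\cA(d_cy)\cap\sum_{c'\in J}\cA(d_{c'}y)
\]
is contained in the sum of the spaces attached to the common faces of $d_cy$ and $d_{c'}y$, $c'\in J$. So we can remove one nonzero component of an element of $\ker\rho$ by subtracting an element of the image of $\partial$, without creating new nonzero components. Induction finishes the proof.
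\end{proof}

Fix such sets $\cF_n$, containing $\alpha$ and the functions that decompose it.

\subsection{Frames}

Put
\[
D=\Delta[2j+1],\qquad \sigma=\{0,\dots,j\}\subset D,\qquad \ell=1+2+\dots+(j+1).
\]
The letter $\tau$ will denote a nonempty face of $D$.

\begin{construction}\label{consBases}
The restrictions $Y(D)\to Y(\tau)$ are open surjections. Hence, for a nonmeager set of $y\in Y(D)$, the complexes \eqref{eqHorn} are exact on every face of $y$, and $\alpha(y|\sigma)\in\sum_c\cA(y|d_c\sigma)$. For such a $y$ choose finite dimensional spaces
\[
U^0_\tau\subset U^1_\tau\subset\dots\subset U^\ell_\tau\subset\cA(y|\tau),
\]
increasing with $\tau$ and spanned by values of members of $\cF_{\dim\tau}$, as follows.
\begin{list}{-}{}
\item Choose the $U^0_\tau$ so that $\alpha(y|\tau)\in U_\tau^0$ when $\dim\tau=j$, and so that $\alpha(y|\sigma)\in\sum_cU^0_{d_c\sigma}$.
\item Given the $U^a_\tau$, choose the $U^{a+1}_\tau$ so that, for every horn of every $\tau$, the kernel of $\rho$ on $\bigoplus U^a_{d_c\tau}$ lies in $\partial\big(\bigoplus U^{a+1}_{d_cd_{c'}\tau}\big)$.
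\end{list}
For each $\tau$ choose a list of members of $\cF_{\dim\tau}$ whose first $n^a_\tau$ values form a basis of $U^a_\tau$, for all $a$.

There are countably many possible lists and integers $n^a_\tau$. We fix one choice that serves for a nonmeager set of $y$. Put $V^a_\tau=k^{n^a_\tau}$ and $V_\tau=V^\ell_\tau$, with the standard inclusions. Evaluating the list at any $z\in Y(\tau)$ gives a linear map
\[
e_z:V_\tau\lra K.
\]
\end{construction}

\begin{defn}
A {\bf frame} over $\tau$ consists of the following data, for all faces $\tau'\subset\tau$.
\begin{enumerate}
\item Linear maps $V_{\tau''}\to V_{\tau'}$ for $\tau''\subset\tau'$, which are functorial and preserve the filtrations. They define maps $\partial$ and $\rho$ as in \eqref{eqHorn}.
\item For each horn of $\tau'$ and each $a<\ell$, linear maps
\[
R:V^a_{\tau'}\to\bigoplus V^{a+1}_{d_c\tau'},\qquad
S:\bigoplus V^a_{d_c\tau'}\to\bigoplus V^{a+1}_{d_cd_{c'}\tau'}
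\]
such that $R\rho+\partial S$ is the inclusion $\bigoplus V^a_{d_c\tau'}\to\bigoplus V^{a+1}_{d_c\tau'}$.
\item For each edge $\tau'$, an element $\psi_{\tau'}\in k$ and an inverse for it. These elements must be multiplicative on triangles.
\item For each $j$-face $\tau'$, a vector $\alpha_{\tau'}\in V^0_{\tau'}$. Their images in the space of each $(j+1)$-face must satisfy the twisted cocycle identity.
\item If $\tau'=\sigma$, vectors $\beta_c\in V^0_{d_c\sigma}$ whose images add up to $\alpha_\sigma$.
\end{enumerate}
The frame {\bf fits} $z\in Y(\tau)$ if the maps $e_{z|\tau'}$ are injective and commute with the maps in (1), and if $\psi_{\tau'}=\psi(z|\tau')$ and $e_{z|\tau'}(\alpha_{\tau'})=\alpha(z|\tau')$.
\end{defn}

Thus a frame is a solution in $k$ of a finite system of polynomial equations over $\F_p$. It restricts to a face by forgetting coordinates.

Let $Z_\tau\subset Y(\tau)$ be the set of simplices that have a fitting frame. By Construction \ref{consBases}, $Z_D$ is nonmeager. (To find $R$ and $S$, define $S$ on $\ker\rho$ by lifting through $\partial$, and define $R$ on the image of a complement of $\ker\rho$.)

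By Theorem \ref{thmAK}, the $Z_\tau$ are Borel and fitting frames can be chosen in a Borel way. The data (1), (3) and (4) of a fitting frame are determined by $z$. The data (2) and (5) belonging to $\tau'$ are constrained only by these determined data on $\tau'$, so we may choose them as functions of $z|\tau'$. We obtain Borel maps $z\mapsto{\rm fr}(z)$, from the $Z_\tau$ to fitting frames, that commute with restriction.

\subsection{The prism argument}

A {\bf coloring} of a simplicial set $N$ is a map $\kappa:N\to D$ that takes nondegenerate simplices to nondegenerate simplices. A {\bf framing} assigns to each nondegenerate simplex $\theta$ a frame over $\kappa\theta$, compatibly with faces. A {\bf section of level $a$} is a family of linear maps $e_\theta:V^a_{\kappa\theta}\to K$ that commutes with the maps (1) of the framing.

The data (3) of a framing define a local system on $N$. By (4), any section $e$ gives a $j$-cocycle $e(\alpha):\theta\mapsto e_\theta(\alpha_{\kappa\theta})$ with values in $K$, twisted by this local system.

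\begin{lemma}\label{lemPrism}
Let $L$ have a coloring $\kappa:L\to\sigma$. Color $L\times\Delta[1]$ by
\[
(v,0)\mapsto\kappa v,\qquad (v,1)\mapsto j+1+\kappa v.
\]
Suppose that $L\times\Delta[1]$ has a framing whose restriction to $L\times0$ is pulled back from a single frame over $\sigma$. Then $e(\alpha)$ is a coboundary, for every section $e$ of level $\ell$ on $L\times1$.
\end{lemma}

\begin{proof}
Consider a section of level $a+1$ on a horn. Its components form a map $\bar e:\bigoplus V^{a+1}_{d_c\tau}\to K$ with $\bar e\partial=0$. By (2), $\bar eR\rho$ is the restriction of $\bar e$ to level $a$. So $\bar eR$ extends the section, at level $a$, over the simplex and its missing face.

The prism over an $n$-simplex $\theta$ of $L$ is obtained from $\theta\times1\cup\partial\theta\times\Delta[1]$ by filling $n+1$ horns. All the $n$-simplices can be treated at the same time. Since $\dim L\le j$, the section $e$ extends at level $0$ over $L\times\Delta[1]$.

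On $L\times0$ the vectors $\beta_c$ are constant, and
\[
e(\alpha)(\theta)=\sum_ce_{d_c\theta}(\beta_c).
\]
A $(j-1)$-simplex $\theta'$ of $L$ misses exactly one color $c$. Assign to it $\psi_{01}^{-1}e_{\theta'}(\beta_0)$ if $c=0$, and $(-1)^ce_{\theta'}(\beta_c)$ otherwise. The coboundary of this cochain is $e(\alpha)$. So the class of $e(\alpha)$ vanishes on $L\times0$, hence on the prism, hence on $L\times1$.
\end{proof}

\section{Deformation of Frames}\label{secDeform}

We now produce the framed prisms needed in Lemma \ref{lemPrism}.

\begin{construction}\label{consType}
For each $\tau$ and $z\in Z_\tau$, write the coordinates of ${\rm fr}(z)$ that belong to $\tau$ itself as fractions $\Phi(t)/\Psi(t)$. Here $\Phi,\Psi$ are polynomials over $F$, $t$ is a tuple in $A$, and $\Psi(t)\ne0$. By Theorem \ref{thmAK} the choices can be made Borel. Collecting them over all faces of $\tau$, we get
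\[
{\rm fr}(z)=Q_\tau(t(z)),\qquad t(z)\in A^{N_\tau},
\]
where the tuple of fractions $Q_\tau$ and the integer $N_\tau$ may still depend on $z$.

The {\bf type} of $y\in Z_D$ consists of:
\begin{list}{-}{}
\item the fractions $Q_\tau$ and the integers $N_\tau$;
\item the set of pairs $(\nu,a)\in\Z^{N_D}\times F^\times$ with $t(y)^\nu=a$;
\item the largest subgroup $A'$ of the form $A^{p^n}$ (the $p^n$-th powers) such that no denominator vanishes on the coset $t(y)(A')^{N_D}$, together with this coset.
\end{list}
The second item is a finitely generated subgroup of a countable group, and $A'$ has finite index in $A$. So there are countably many types. Fix one that occurs on a nonmeager set.

Let $Z'_\tau\subset Z_\tau$ consist of those $z$ whose fractions, relations $t(z)^\nu=a$, and coset are exactly the ones that the type prescribes on $\tau$. These sets are Borel and are preserved by restriction. As $Z'_D$ is nonmeager, it is comeager in the fiber of $Y(D)\to Y^{(s)}(D)$ over some point $\bar y$, for some $s$. Restriction is an open surjection from this fiber to the fiber over $\bar y|\tau$. Therefore
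\begin{equation}\label{eqComeager}
Z'_\tau\text{ is comeager in the fiber of }Y(\tau)\to Y^{(s)}(\tau)\text{ over }\bar y|\tau .
\end{equation}

Finally, define abelian groups
\[
T_\tau=\{u\in(A')^{N_\tau}:u^\nu=1\text{ whenever }t(z)^\nu\in F\}.
\]
They do not depend on $z\in Z'_\tau$, and projection gives homomorphisms $T_\tau\to T_{\tau'}$ for $\tau'\subset\tau$.
\end{construction}

\begin{lemma}\label{lemDeform}
Let $z_0\in Z'_\tau$. Then $t(z)/t(z_0)\in T_\tau$ for every $z\in Z'_\tau$. Moreover $Q_\tau(t(z_0)u)$ is a frame for every $u\in T_\tau$.
\end{lemma}

\begin{proof}
The first statement holds because $z$ and $z_0$ have the same relations and the same coset. For the second, no denominator vanishes at $t(z_0)u$. After clearing denominators, the equations of a frame become polynomials over $F$ that vanish at $t(z_0)$. By Corollary \ref{corBinomial} they vanish at $t(z_0)u$.
\end{proof}

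The new frames need not fit any simplex of $Y$. Lemma \ref{lemPrism} does not require them to.

With $s$ as in \eqref{eqComeager}, let
\[
X'=X\times_{Y^{(s)}}W\cG^{(s)}
\]
be the homotopy fiber of $X\to Y^{(s)}$. It is a principal $\cG^{(s)}$-bundle over $X$, so it is degreewise finite. It is connected, because $\pi$ maps onto $\pi_1Y^{(s)}$. Fix a vertex $x_0$ of $X'$.

\begin{prop}\label{propDies}
There are a degreewise finitely generated simplicial abelian group $B$ and a map $\lambda:X'\to B$, with $\lambda(x_0)=0$, such that the class of $\alpha$ vanishes on the homotopy fiber $X''$ of $\lambda$.
\end{prop}

\begin{proof}
Call a simplex of a product $N\times D$ {\it regular} if its image in $D$ is nondegenerate. We write it as $(\theta,\tau)$. A regular simplex is embedded.

The two maps $X'\times D\to Y^{(s)}$ given by $\iota$ and by $\bar y$ are both null-homotopic. By homotopy lifting, the map $X'\times D\to X\to Y$ is homotopic to a map lying over $\bar y$. By \eqref{eqComeager} and Lemma \ref{lemPosition}, it is homotopic to a map
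\[
g:X'\times D\lra Y
\]
with $g(\theta,\tau)\in Z'_\tau$ for every regular simplex. Put $y_0=g|(x_0\times D)$.

Let $\widetilde B_n$ be the group of families $u(\theta,\tau)\in T_\tau$, indexed by the regular simplices of $\Delta[n]\times D$ and compatible with faces. These groups form a simplicial abelian group $\widetilde B$. A map $N\to\widetilde B$ is the same as a compatible family on the regular simplices of $N\times D$. By Lemma \ref{lemDeform}, the formula
\[
\lambda(\theta,\tau)=t(g(\theta,\tau))\,/\,t(y_0|\tau)
\]
defines a map $\lambda:X'\to\widetilde B$ with $\lambda(x_0)=0$. Let $B$ be the simplicial subgroup generated by its image. It is degreewise finitely generated. Let $X''$ be the pullback along $\lambda$ of the space of paths in $B$ that start at $0$.

Forget the degeneracies of $X''$, take the $j$-skeleton, and let $L$ be its barycentric subdivision. The last vertex map $w:L\to X''$ is injective on $H^j$ with any local coefficients. Coloring each barycenter by the dimension of its simplex gives a coloring $L\to\sigma$.

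The map $w$ consists of a map $w':L\to X'$ and a homotopy $H:L\times\Delta[1]\to B$ from $0$ to $\lambda w'$. Color the prism as in Lemma \ref{lemPrism}. To a nondegenerate simplex $\theta$ of color $\tau$ assign
\[
Q_\tau\big(t(y_0|\tau)\,H(\theta,\tau)\big).
\]
By Lemma \ref{lemDeform} this is a framing. On $L\times0$ it is pulled back from ${\rm fr}(y_0|\sigma)$. On $L\times1$ it equals ${\rm fr}(g(w'\theta,\tau))$, so the maps $e_{g(w'\theta,\tau)}$ form a section of level $\ell$ there.

The cocycle of this section is the pullback of $\alpha$ along $L\to X'\times D\overset g\to Y$. By Lemma \ref{lemPrism} it is a coboundary. This map is homotopic to $L\to X''\to X\to Y$. So the class of $\alpha$ vanishes on $L$, and therefore on $X''$.
\end{proof}

\section{Classes of Lowest Degree}\label{secProofB}

It remains to see that the conclusion of Proposition \ref{propDies} is impossible.

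\begin{lemma}\label{lemSurvive}
Let $X''\to X'\to X$ be as above, and let $\cL$ be a local system of one dimensional $K$-vector spaces on $X$. If $H_n(X;\cL)=0$ for $n<j$, then $H_j(X'';\cL)\to H_j(X;\cL)$ is onto.
\end{lemma}

\begin{proof}
The homology groups $H_c(\cG^{(s)};K)$ of the fiber of $X'\to X$ are finite dimensional, and $\pi$ acts on them through a finite $p$-group. So they are iterated extensions of trivial modules. For every such module $M$ we have $H_n(X;\cL\otimes M)=0$ when $n<j$. The Serre spectral sequence gives $H_n(X';\cL)=0$ for $n<j$, and
\[
H_j(X';\cL)=H_j(X;\cL\otimes H_0(\cG^{(s)};K)).
\]
Taking for $M$ the kernel of $H_0(\cG^{(s)};K)\to K$, we see that this group maps onto $H_j(X;\cL)$.

Next, $X''\to X'$ is a principal bundle for the simplicial abelian group $\Omega B$. Let $\Omega_0B$ be its identity component. The ring $R=K[\pi_0\Omega B]$ is commutative and noetherian; let $\mathfrak m$ be its augmentation ideal. The Serre spectral sequence is a spectral sequence of $R$-modules, with
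\[
E^2_{n,c}=H_n(X';\cL\otimes R)\otimes_KH_c(\Omega_0B;K).
\]
The complex $C_*(X';\cL\otimes R)_{\mathfrak m}$ consists of finitely generated free modules over a local ring. Its reduction modulo $\mathfrak m$ has no homology below degree $j$, so its minimal model starts in degree $j$. Hence it has no homology below degree $j$, and its $H_j$ maps onto $H_j(X';\cL)$. After localizing the spectral sequence, we find that $H_j(X'';\cL)_{\mathfrak m}$ maps onto $H_j(X';\cL)$. The target is killed by $\mathfrak m$, so the map is onto before localizing.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that $H_n(Y;\F_p)$ is countable for all $n\le m$. By Proposition \ref{propDec}, some $\alpha_i$ is decomposable. By Proposition \ref{propDies}, its class vanishes on $X''$.

Apply Lemma \ref{lemSurvive} to the dual of $K_{\psi_i}$, using the minimality of $j_i$. It shows that
\[
H^{j_i}(X;K_{\psi_i})\lra H^{j_i}(X'';K_{\psi_i})
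\]
is injective. This contradicts the choice of $\alpha_i$ in Construction \ref{consAlpha}.
\end{proof}

\chapter{Finite Complexes at Almost All Primes}\label{ch2}

In this Chapter $X$ is a connected finite complex.

Section \ref{secNil} studies its nilpotent covers when the trivial character is isolated. The link between characters and the homology of abelian covers goes back to Dwyer and Fried \cite{DF}; for completed homology see \cite{PS}. The passage from there to a nilpotent completion is in the spirit of the work of Dror and Dwyer on prenilpotent spaces \cite{DD}.

Section \ref{secDich} proves Theorem A, and Section \ref{secEx} gives examples.

\section{Nilpotent Covers}\label{secNil}

Throughout this Section the trivial character is isolated in $\cV(X;\C)$.

Let $\Gamma$ be a finitely generated nilpotent group, with pro-$p$ completion $\Gamma_p$, and let $I$ denote the augmentation ideal. The ring $\Z[\Gamma]$ is noetherian, and its polycentral ideals have the Artin-Rees property \cite[Chap.~11]{Pa}. Hence $I$-adic completion is exact on finitely generated $\Q[\Gamma]$-modules. Likewise $(p,I)$-adic completion is exact on finitely generated $\Z[\Gamma]$-modules, and it takes $\Z[\Gamma]$ to $\Z_p[[\Gamma_p]]$.

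\begin{lemma}\label{lemNil}
Let $\Gamma$ be a torsion-free nilpotent quotient of $\pi$. For all but finitely many $p$, the homology $H_*(X;\Z_p[[\Gamma_p]])$ is finitely generated over $\Z_p$, and $\Gamma_p$ acts nilpotently on it.
\end{lemma}

\begin{proof}
We first show that the $I$-adic completion $\widehat M$ of $H_*(X;\Q[\Gamma])$ is finite dimensional, by induction on the Hirsch length.

Suppose that $\Gamma$ is abelian. The support of the total homology of a finite free complex is the set of points where its fiber is not acyclic. By hypothesis $I$ is an isolated point of this set, so $\widehat M$ has finite length.

Suppose that $\Gamma$ is not abelian. The central elements having a power in $[\Gamma,\Gamma]$ form a nonzero free abelian group, and the quotient of $\Gamma$ by it is torsion-free. Let $z$ be a member of a basis. Then $\Gamma/\langle z\rangle$ is torsion-free. Put $w=z-1$. By the Wang sequence and induction, $\widehat M/w\widehat M$ is finite dimensional. So $\widehat M$ is a finitely generated $\Q[[w]]$-module, of rank $n$ say. The group $\Gamma$ acts linearly on $\widehat M[1/w]$ over $\Q((w))$. Some power $z^e$, $e>0$, is a product of commutators and has determinant $1$. Thus $(1+w)^{en}=1$, and $n=0$. This completes the induction.

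Now let $M=H_*(X;\Z[\Gamma])$. By what we have shown, the finitely generated abelian group $I^cM/I^{c+1}M$ is finite for some $c$. If $p$ does not divide its order, then $I^cM=(p,I)I^cM$. So $I^c$ kills the $(p,I)$-adic completion of $M$, which is $H_*(X;\Z_p[[\Gamma_p]])$. The Lemma follows.
\end{proof}

\begin{lemma}\label{lemHirsch}
Every torsion-free nilpotent quotient of $\pi$ has Hirsch length at most $\dim X$. If $\Gamma$ is such a quotient of maximal Hirsch length, then $\Gamma_p$ is the pro-$p$ completion of $\pi$ for all but finitely many $p$.
\end{lemma}

\begin{proof}
Let $\Gamma$ have Hirsch length $h$, and take $p$ as in Lemma \ref{lemNil}. The modules $M_n=H_n(X;\F_p[[\Gamma_p]])$ are finite. Let $M_e$ be the top nonzero one. The pro-$p$ group $\Gamma_p$ satisfies Poincar\'e duality in dimension $h$ \cite[I.4.5]{Se}. So in continuous homology $H_h(\Gamma_p;M_e)\cong M_e^{\Gamma_p}\ne0$. This corner term survives in the spectral sequence
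\[
H_a(\Gamma_p;M_n)\Longrightarrow H_{a+n}(X;\F_p),
\]
and hence $h\le\dim X$.

Let $h$ be maximal, and let $N$ be the kernel of $\pi\to\Gamma$. The group $\pi/[N,\pi]$ is finitely generated and nilpotent, so maximality makes $N/[N,\pi]$ finite. Suppose that $p$ does not divide its order. In a finite $p$-group quotient $\bar\pi$ of $\pi$, the image $\bar N$ then satisfies $\bar N=[\bar N,\bar\pi]$. So $\bar N=1$.
\end{proof}

\section{The Dichotomy}\label{secDich}

We use the model $Y=\Wb\cG$ of Section \ref{secModel}. We also use three standard facts about the continuous cohomology of simplicial pro-$p$ groups (see \cite{Qu}, \cite{Mo}). It is invariant under weak equivalence, it satisfies the Hurewicz theorem, and an extension has a Serre spectral sequence, obtained as the colimit over the finite quotients.

\begin{prop}\label{propGood}
Suppose that $G=\pi_1Y$ is nilpotent, and that $H_*(X;\Z_p[[G]])$ is finitely generated over $\Z_p$ with nilpotent $G$-action. Then $X$ is $\Z/p$-good and $Y$ is nilpotent.
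\end{prop}

\begin{proof}
Call a simplicial pro-$p$ group $\mathcal H$ {\it tame} if
\[
H^n_{\rm cont}(\Wb\mathcal H;\F_p)\lra H^n(\Wb\mathcal H;\F_p)
\]
is an isomorphism of finite groups for all $n$. The same then holds for all finite $p$-primary continuous coefficient modules, since their composition factors are trivial. Comparing Serre spectral sequences, we see that an extension of tame groups is tame.

The spaces $K(\Z_p,n)$ and $K(\Z,n)$ have the same mod $p$ cohomology as the tower $\{K(\Z/p^s,n)\}$ \cite[Chaps.~III, VI]{BK}. So $\mathcal H$ is tame if it has finitely many nonzero homotopy groups, each an iterated extension of copies of $\Z_p$ and $\Z/p$.

Let $Y[n]$ be the Postnikov sections of $Y$, which are the classifying spaces of quotients of $\cG$. A tilde will denote the universal cover. By \eqref{eqCont}, the continuous mod $p$ cohomology of $\widetilde Y$ is dual to $H_*(X;\F_p[[G]])$, so it is finite.

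Suppose that $\pi_2Y,\dots,\pi_nY$ are finitely generated over $\Z_p$. The exact sequence
\[
H^{n+1}_{\rm cont}(\widetilde Y;\F_p)\lra\Hom_{\rm cont}(\pi_{n+1}Y,\F_p)\lra H^{n+2}_{\rm cont}(\widetilde Y[n];\F_p)
\]
has finite outer terms, so $\pi_{n+1}Y$ is finitely generated too. By induction the groups defining $Y[n]$ and $\widetilde Y[n]$ are tame for all $n$, and hence so are those defining $Y$ and $\widetilde Y$. Together with \eqref{eqCont}, this shows that $X$ is good.

It also shows that $H_*(\widetilde Y;\Z/p^e)=H_*(X;(\Z/p^e)[[G]])$. This module is nilpotent, of a class bounded independently of $e$. Suppose inductively that $Y[n]$ is nilpotent. Then $G$ acts nilpotently on each integral homology group of $\widetilde Y[n]$ \cite[II.2]{HMR}. In the exact sequence
\[
H_{n+2}(\widetilde Y[n];\Z/p^e)\lra\pi_{n+1}Y/p^e\lra H_{n+1}(\widetilde Y;\Z/p^e)
\]
the outer terms therefore have nilpotency class bounded independently of $e$. So $G$ acts nilpotently on $\pi_{n+1}Y$, which completes the induction.
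\end{proof}

\begin{proof}[Proof of Theorem A]
Lemmas \ref{lemNil} and \ref{lemHirsch} and Proposition \ref{propGood} show that (3) implies (2). Clearly (2) implies (1).

Suppose that (3) fails. Let $\cV\subset\Spec\Z[H_1X]$ be the set of points at which $X$ has nonzero cohomology with coefficients in the residue field. It is closed, it contains the section over $\Spec\Z$ given by the trivial character, and its geometric fibers are the characteristic varieties.

The local dimension of the fibers of a morphism of finite type is upper semicontinuous on the source \cite[13.1.3]{EGA}. Along our section it is positive at the generic point of $\Spec\Z$, so it is positive at every prime. Hence for every $p$ some $\cV^d(X;\overline\F_p)$ has a component of positive dimension through $1$. By Theorem B, (1) fails.
\end{proof}

\section{Examples. The Exceptional Primes}\label{secEx}

\subsection{Complexes that are bad at every prime}

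\begin{cor}\label{corBad}
A connected finite complex $X$ is $\Z/p$-bad for every prime $p$ in each of the following cases.
\begin{enumerate}
\item $H_1(X;\Q)\ne0$ and $\chi(X)\ne0$.
\item $\pi_1X$ has a torsion-free nilpotent quotient of Hirsch length greater than $\dim X$.
\end{enumerate}
\end{cor}

\begin{proof}
In case (1) every character lies in $\cV(X;\C)$, because twisting does not change the Euler characteristic. In case (2) the trivial character is not isolated, by Lemma \ref{lemHirsch}. Apply Theorem A.
\end{proof}

Case (1) includes closed hyperbolic manifolds of even dimension with positive first Betti number. Case (2) includes every finite complex whose fundamental group has an infinite dimensional Malcev completion. It also includes the exterior of any link in $S^3$ with at least three components, since such an exterior is homotopy equivalent to a $2$-complex.

\subsection{K\"ahler manifolds}

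\begin{cor}
Let $X$ be a formal connected finite complex, for example a compact K\"ahler manifold \cite{DGMS}. If $H^*(X;\C)$ is free over the exterior algebra on $H^1(X;\C)$, then $X$ is $\Z/p$-good for all but finitely many $p$. Otherwise it is $\Z/p$-bad for every $p$.
\end{cor}

\begin{proof}
By \cite[Theorem B]{DP}, the germ of $\cV(X;\C)$ at $1$ is isomorphic to the germ at $0$ of the cone of classes $a\in H^1(X;\C)$ for which the complex $(H^*(X;\C),a\cup-)$ is not exact. By \cite[Section 4]{AAH}, this cone is $\{0\}$ exactly when the module is free.
\end{proof}

\subsection{A conjecture about the exceptional primes}

The exceptions in Theorem A cannot be removed. For $n\ge1$, consider $S^1\vee(S^2\cup_ne^3)$. If $p\nmid n$ it is mod $p$ equivalent to a circle, so it is good. If $p\mid n$ it is bad by Theorem B. Thus the possible sets of bad primes of a finite complex are exactly the finite sets and the set of all primes.

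More bad primes can be found by passing to covers. Let $X_1\to X$ be a regular cover whose group $Q$ is a finite $p$-group. By the fiber lemma \cite[Chap.~II, 5.1]{BK}, the completion of $X_1$ is the corresponding cover of $X^\wedge_p$. The module $\F_p[Q]$ is an iterated extension of trivial modules, so $X_1$ is good whenever $X$ is. Hence, if $X$ is $\Z/p$-good, the trivial character is isolated in $\cV(X_1;\overline\F_p)$ for every such cover.

This gives no information when all these covers have first Betti number zero. We expect the complete answer to be the following, but we have not proved either implication.

\begin{conj}
A connected finite complex is $\Z/p$-good if and only if the mod $p$ Betti numbers of its connected regular covers of $p$-power degree are bounded.
\end{conj}

\appendix

\chapter{Generic Simplices}\label{appA}

This Appendix proves the statements about generic simplices used in Chapter \ref{ch1}. Spans are taken over $k$.

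We use the following facts from \cite{Ke}. Analytic sets have the Baire property. A comeager subset of a product of Polish spaces has comeager sections over generic points (Kuratowski-Ulam). For a continuous open surjection of Polish spaces, a set with the Baire property is meager, or comeager, exactly when its preimage is. We also need a selection theorem.

\section{Selection and General Position}

\begin{thm}[{Arsenin-Kunugui, \cite[18.18]{Ke}}]\label{thmAK}
Let $Z$ be a standard Borel space, $W$ a Polish space, and $E\subset Z\times W$ a Borel set whose sections $E_z$ are $\sigma$-compact. Then $\{z:E_z\ne\emptyset\}$ is Borel, and on this set there is a Borel function $f$ with $f(z)\in E_z$.
\end{thm}

\begin{lemma}\label{lemParam}
Let $L\subset P$ be an inclusion of finite simplicial sets that is a weak equivalence. Then $Y(P)\to Y(L)$ is an open surjection. Moreover, there are a compact metrizable space $\Xi$ and a continuous open surjection
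\[
\gamma:Y(L)\times\Xi\lra Y(P)\qquad\text{with}\qquad\gamma(z,\xi)|L=z .
\]
\end{lemma}

\begin{proof}
The maps of finite sets
\[
Y^{(s+1)}(P)\lra Y^{(s+1)}(L)\times_{Y^{(s)}(L)}Y^{(s)}(P)
\]
are onto, by the lifting property of Kan fibrations. This proves the first statement.

Let $\Xi$ be the space of compatible sequences of sections $\xi^{(s)}:Y^{(s)}(L)\to Y^{(s)}(P)$, and let $\gamma$ be evaluation. Suppose that sections are given up to stage $s$, and that $y\in Y(P)$ satisfies $y^{(s)}=\xi^{(s)}(y^{(s)}|L)$. By the surjectivity above, we can continue the sequence so that this equation holds at all stages. So $\gamma$ is open. Taking $s=0$ shows that it is onto.
\end{proof}

\begin{lemma}[General position]\label{lemPosition}
Let $N$ be a countable simplicial set, $g_0:N\to Y$ a map, and $s\ge0$. For some of the embedded simplices $\theta:\Delta[n]\to N$, suppose given a set $Z_\theta\subset Y_n$ that is comeager in the fiber of $Y_n\to Y^{(s)}_n$ through $g_0\theta$. Then $g_0$ is homotopic to a map $g$ with $g\theta\in Z_\theta$ for all these $\theta$.
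\end{lemma}

\begin{proof}
Consider the homotopies $N\times\Delta[1]\to Y$ that start at $g_0$ and are constant in $Y^{(s)}$. They form a nonempty compact metrizable space. By the Baire category theorem it is enough to show that evaluation at $\theta\times1$ is an open map.

Let $H$ be such a homotopy, let $s'\ge s$, and let $z\in Y_n$ agree with $H(\theta\times1)$ in $Y^{(s')}$. Let $v$ be a vertex of $\theta$. The inclusion
\[
(N\times0)\cup(v\times\Delta[1])\cup(\theta\times1)\subset N\times\Delta[1]
\]
is a weak equivalence. Map the first two pieces by $H$ and the third by $z$. These agree where they meet, since $Y$ has only one vertex. The resulting map extends to a homotopy that coincides with $H$ in $Y^{(s')}$. This proves openness.
\end{proof}

\section{Moving Functions to a Subcomplex}

The next Lemma is a Baire category form of the familiar argument in stability theory that recovers a canonical base from a sequence of independent copies.

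\begin{lemma}\label{lemPin}
Let $Z$ and $\Xi$ be nonempty Polish spaces. Let $U(z)$ be spanned by finitely many Borel functions $Z\to K$, and $W(z,\xi)$ by finitely many Borel functions $Z\times\Xi\to K$. There are $\xi_1,\xi_2,\dots\in\Xi$ such that, for generic $(z,\xi)$,
\[
U(z)\cap W(z,\xi)\subset\sum_{n\ge1}W(z,\xi_n).
\]
\end{lemma}

\begin{proof}
For a point $(z,\xi_0,\xi_1,\dots)$ of $Z\times\Xi^{\mathbb N}$ put $U_n=U(z)\cap W(z,\xi_n)$. Let $E_n$ be the analytic set where $U_n\not\subset\sum_{n'\ne n}U_{n'}$. If $U$ is spanned by $a$ functions, no point lies in more than $a$ of the $E_n$, since vectors witnessing these conditions are linearly independent.

Suppose that $E_0$ is not meager. Then it is comeager in a nonempty open set given by conditions $z\in O$, $\xi_0\in O_0,\dots,\xi_t\in O_t$. By symmetry, for $n>t$ the set $E_n$ is comeager in the open set given by $z\in O$, $\xi_1\in O_1,\dots,\xi_t\in O_t$ and $\xi_n\in O_0$. Any $a+1$ of these open sets meet, which is a contradiction.

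So $E_0$ is meager. By the Kuratowski-Ulam theorem, a generic sequence $\xi_1,\xi_2,\dots$ has the required property.
\end{proof}

Let $L\subset P$ be finite simplicial sets. Call a list of subcomplexes $N_1,\dots,N_t$ covering $P$ {\bf admissible} if, for every $a$,
\[
N_a\cap(L\cup N_1\cup\dots\cup N_{a-1})=(N_a\cap L)\cup\bigcup_{c<a,\ N_c\subset N_a}N_c ,
\]
and the inclusion of this subcomplex into $N_a$ is a weak equivalence. We need two examples. In both, the faces $\tau$ are listed by increasing dimension.

\medskip
(i) $P=\Delta[j]\times P'$ with $P'$ contractible, $L=\Delta[j]\times\{0\}$ for a vertex $0$ of $P'$, and $N_\tau=\tau\times P'$ for the nonempty faces $\tau$ of $\Delta[j]$. The inclusions are $\tau\times\{0\}\cup\partial\tau\times P'\subset\tau\times P'$.

(ii) $P=\Delta[n]$, $L$ is a face containing a vertex $v$, and $N_\tau=\tau$ for the faces $\tau$ containing $v$. The inclusion is the identity if $\tau\subset L$, and is a horn otherwise.

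\begin{prop}\label{propMove}
Let $N_1,\dots,N_t$ be admissible, and let $J$ be a set of indices. For $y\in Y(P)$, let $U$ be spanned by finitely many Borel functions of $y|L$. For $a\in J$, let $W_a$ be spanned by finitely many Borel functions of $y|N_a$. Then there are spaces $W'_a$, each spanned by countably many Borel functions of $y|(L\cap N_a)$, such that for generic $y$
\[
U\cap\sum_{a\in J}W_a\subset\sum_{a\in J}W'_a .
\]
\end{prop}

\begin{proof}
Extend a map $z\in Y(L)$ over $N_1,N_2,\dots$ in turn, using Lemma \ref{lemParam} with a new parameter at each step. Open surjections are stable under base change and composition. So we get a continuous open surjection $\gamma:Y(L)\times\Xi\to Y(P)$ with $\gamma(z,\xi)|L=z$.

By admissibility and induction, $\gamma(z,\xi)|N_a$ is a continuous function of $z|(L\cap N_a)$ and $\xi$. Apply Lemma \ref{lemPin} to $U$ and $\sum W_a$, pulled back along $\gamma$. Once $\xi$ is fixed at a value $\xi_n$, the functions spanning $W_a$ become Borel functions of $z|(L\cap N_a)$. Let $W'_a$ be spanned by these functions, for all $n$.
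\end{proof}

\chapter{Linear Independence of $p$-adic Powers}\label{appB}

This Appendix describes the algebraic relations over $F$ among elements of $A$, in the notation of Construction \ref{consField}. The proof is the usual argument on a shortest relation, with Hasse derivatives. For related results on the algebraic independence of $p$-adic powers, see \cite{AMP}.

\section{Binomial Relations}

\begin{lemma}\label{lemIndep}
Elements of $A$ that lie in distinct cosets of $F^\times$ are linearly independent over $F$.
\end{lemma}

\begin{proof}
Let $a\in A$ and $n\ge1$, and choose $p^e>n$. Since $A\cap F$ is dense in $A$, we can write $a=a_0a_1^{p^e}$ with $a_0\in F$ and $a_1\in A$. The operator $\partial^{[n]}$ commutes with multiplication by $p^e$-th powers, and it preserves $F$. So it preserves the line $Fa$.

Suppose that $w_1+\dots+w_t=0$ is a shortest relation whose terms are nonzero and lie in distinct lines of this form. Dividing by $w_1$, we may assume that $w_1=1$. Applying $\partial^{[n]}$ gives a shorter relation, so $\partial^{[n]}w_2=0$ for all $n\ge1$. Then $w_2\in\F_q$, so $w_2$ lies in the same line as $w_1$. This is a contradiction.
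\end{proof}

\begin{cor}\label{corBinomial}
Let $t,u\in A^N$, and suppose that $u^\nu=1$ for every $\nu\in\Z^N$ with $t^\nu\in F$. Then every polynomial over $F$ that vanishes at $t$ vanishes at $tu$.
\end{cor}

\begin{proof}
Group the monomials of the polynomial according to the coset of $t^\nu$ modulo $F^\times$. By Lemma \ref{lemIndep}, the sum of each group vanishes at $t$. Within a group the value $u^\nu$ is constant, so the sum also vanishes at $tu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMP} J.-P. Allouche, M. Mend\`es France, A. J. van der Poorten: \emph{Ind\'ependance alg\'ebrique de certaines s\'eries formelles}. Bull. Soc. Math. France 116 (1988), 449-454.

\bibitem{AAH} A. Aramova, L. L. Avramov, J. Herzog: \emph{Resolutions of monomial ideals and cohomology over exterior algebras}. Trans. Amer. Math. Soc. 352 (2000), 579-594.

\bibitem{BF} J. Benabent Guerrero, R. Flores: \emph{Bousfield-Kan completion and very large groups}. arXiv:2511.02582.

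\bibitem{Bo} A. K. Bousfield: \emph{On the $p$-adic completions of nonnilpotent spaces}. Trans. Amer. Math. Soc. 331 (1992), 335-359.

\bibitem{BK} A. K. Bousfield, D. M. Kan: \emph{Homotopy limits, completions and localizations}. Lecture Notes in Mathematics 304, Springer, 1972.

\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan: \emph{Real homotopy theory of K\"ahler manifolds}. Invent. Math. 29 (1975), 245-274.

\bibitem{DP} A. Dimca, S. Papadima: \emph{Nonabelian cohomology jump loci from an analytic viewpoint}. Commun. Contemp. Math. 16 (2014); arXiv:1206.3773.

\bibitem{DD} E. Dror, W. G. Dwyer: \emph{A stable range for homology localization}. Illinois J. Math. 21 (1977), 675-684.

\bibitem{DDK} E. Dror, W. G. Dwyer, D. M. Kan: \emph{An arithmetic square for virtually nilpotent spaces}. Illinois J. Math. 21 (1977), 242-254.

\bibitem{DF} W. G. Dwyer, D. Fried: \emph{Homology of free abelian covers, I}. Bull. London Math. Soc. 19 (1987), 350-352.

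\bibitem{Go} N. Golub: \emph{Wedges, rational completion and $\Q$-bad spaces}. arXiv:2610.12255.

\bibitem{EGA} A. Grothendieck: \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}. Publ. Math. IH\'ES 28 (1966).

\bibitem{HMR} P. Hilton, G. Mislin, J. Roitberg: \emph{Localization of nilpotent groups and spaces}. North-Holland, 1975.

\bibitem{IM1} S. O. Ivanov, R. Mikhailov: \emph{On discrete homology of a free pro-$p$-group}. Compos. Math. 154 (2018), 2195-2204.

\bibitem{IM2} S. O. Ivanov, R. Mikhailov: \emph{A finite $\Q$-bad space}. Geom. Topol. 23 (2019), 1237-1249.

\bibitem{Ke} A. S. Kechris: \emph{Classical descriptive set theory}. Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{Mo} F. Morel: \emph{Ensembles simpliciaux profinis et interpr\'etation g\'eom\'etrique du foncteur $T$}. Bull. Soc. Math. France 124 (1996), 347-373.

\bibitem{PS} S. Papadima, A. I. Suciu: \emph{Jump loci in the equivariant spectral sequence}. Math. Res. Lett. 21 (2014); arXiv:1302.4075.

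\bibitem{Pa} D. S. Passman: \emph{The algebraic structure of group rings}. Wiley, 1977.

\bibitem{Qu} D. Quillen: \emph{An application of simplicial profinite groups}. Comment. Math. Helv. 44 (1969), 45-60.

\bibitem{RB} A. Radulescu-Banu: \emph{Cofibrance and completion}. Ph.D. thesis, M.I.T., 1999.

\bibitem{Se} J.-P. Serre: \emph{Galois cohomology}. Springer, 1997.

\end{thebibliography}

\end{document}
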